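\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\newcommand{\K}{\mathbb{K}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\W}{\mathcal{W}}
\newcommand{\C}{\mathcal{C}}
\newcommand{\Tw}{\operatorname{Tw}}
\newcommand{\cone}{\operatorname{cone}}

\title{Absorbed summands in wrapped Fukaya categories of Weinstein balls}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
In every dimension $2n\ge 14$ we construct Weinstein balls $X,Y$ such that, over every field, $Y$ has non-zero symplectic cohomology while $X$ and the boundary connected sum $X\natural Y$ have equivalent wrapped Fukaya categories. So the Floer-theoretic form of Kneser's finiteness theorem is false. It follows that the symplectic cohomology of a finite type Weinstein manifold can have infinitely many idempotents, and that a smooth Calabi--Yau category can be equivalent to a proper direct factor of itself. The balls are obtained from cotangent bundles by removing Lagrangian disks which invert prescribed matrices over the group ring.
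\end{abstract}

\maketitle

\section{Introduction}

\subsection{Boundary connected sums and Floer theory}

By Kneser's theorem, a closed $3$-manifold is not a connected sum of arbitrarily many non-trivial pieces. There is also a prime decomposition theorem for tight contact $3$-manifolds \cite{Colin,DG}, and Stein fillings split along with their boundaries \cite{CE}. In higher dimensions, parts of this picture are known to fail \cite{BCS,GNW}. The finiteness statement raises a purely symplectic problem, because there are exotic \emph{Weinstein balls}: Weinstein domains that are diffeomorphic to $B^{2n}$ but not deformation equivalent to the standard ball. Can one Weinstein domain split off arbitrarily many of them?

Counting handles does not help, since for $n\ge3$ every Weinstein ball has a presentation with at most three critical points \cite{Laz1}. The Grothendieck group of the wrapped Fukaya category does not help either, since it vanishes for balls \cite{Laz1,Laz2}. What does detect exotic summands is the splitting of Floer invariants. Let $\W(X)$ be the wrapped Fukaya category over a field $\K$, and let $\Tw\W(X)$ be its category of twisted complexes. Then
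\begin{equation}\label{eq:sum}
\Tw\W(X\natural Y)\simeq\Tw\W(X)\times\Tw\W(Y),\qquad SH^*(X\natural Y)\cong SH^*(X)\times SH^*(Y).
\end{equation}
McLean \cite{McLean} distinguished the iterated sums of an exotic ball in this way, by counting the idempotents in symplectic cohomology.

This suggests a Floer-theoretic version of Kneser's theorem: the category $\Tw\W(X)$ should have a bounded number of non-zero orthogonal factors. In particular, adding a summand $Y$ with $SH^*(Y)\neq0$ should always change the category. Our main result is that both statements are false.

\begin{theorem}\label{thm:main}
For each $n\ge7$, there are Weinstein balls $X^{2n},Y^{2n}$ such that for every field $\K$ we have $SH^*(Y;\K)\ne0$ and there is a quasi-equivalence of $\Z$-graded $A_\infty$-categories
\[
\Tw\W(X;\K)\simeq\Tw\W(X\natural Y;\K).
\]
\end{theorem}

See Section \ref{sec:proof} for the proof. As far as we know, the Floer-theoretic question was open, although we have not seen it recorded as a formal conjecture. We do \emph{not} settle the geometric question, since we do not know whether $X$ and $X\natural Y$ are deformation equivalent. Theorem \ref{thm:main} shows that neither wrapped Fukaya categories over fields nor symplectic cohomology rings can tell them apart. Write $X_k$ for the sum of $X$ and $k$ copies of $Y$.

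\begin{corollary}
Either some $X_j$ splits off arbitrarily many copies of the exotic ball $Y$, or the balls $X_k$ are pairwise not deformation equivalent although they all have the same non-zero wrapped Fukaya category.
\end{corollary}

\begin{proof}
The categories agree by \eqref{eq:sum} and induction. If $X_j\cong X_{j+k}$ for some $k\geq1$, then $X_j\cong X_{j+ik}$ for all $i$.
\end{proof}

\subsection{Idempotents in symplectic cohomology}

For a Weinstein domain, the closed-open map is a ring isomorphism from symplectic cohomology to the Hochschild cohomology of the wrapped category, and this category is smooth and Calabi--Yau \cite{Ganatra,CDGG,GPS}. So Theorem \ref{thm:main} has a closed string version.

\begin{corollary}\label{cor:SH}
Over every field, $SH^*(X)\cong SH^*(X)\times SH^*(Y)$ as graded rings. In particular, $SH^0(X)$ contains infinitely many pairwise orthogonal non-zero idempotents.
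\end{corollary}

\begin{proof}
Hochschild cohomology is Morita invariant, so $SH^*(X)\cong SH^*(X\natural Y)$. Now apply \eqref{eq:sum} repeatedly.
\end{proof}

Hence McLean's invariant is infinite for $X$. The same holds for $Z\natural X$, for any Weinstein domain $Z^{2n}$, and this domain is almost symplectomorphic to $Z$.

\begin{example}
A smooth and proper category has finite-dimensional $HH^0$, and a variety has finitely many connected components. So neither kind of category is equivalent to a proper direct factor of itself. By Theorem \ref{thm:main}, a smooth Calabi--Yau category can be.
\end{example}

\begin{example}
The domain $X\natural T^*S^n_{flex}$ has the same wrapped category as $X$. By \cite{Laz1}, it is obtained from the standard ball by attaching one handle along a Legendrian sphere $\Lambda$. The co-core generates, and its endomorphism algebra is the Chekanov--Eliashberg algebra of $\Lambda$ \cite{BEE,Ekholm}. So this algebra is derived Morita equivalent to its product with a non-zero algebra.
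\end{example}

\subsection{Grothendieck groups and self-similar algebras}

There is a simple constraint on absorbed summands. The group $K_0(\Tw\W(X))$ is finitely generated; in fact, it is a quotient of $H^n(X;\Z)$ \cite{Laz2}. If $\Tw\W(X)\simeq\Tw\W(X\natural Y)$, then this group is isomorphic to its direct sum with $K_0(\Tw\W(Y))$, which must therefore vanish. For instance, $Y$ cannot be the cotangent bundle of a sphere.

The vanishing of $K_0$ is also useful. Our equivalence is first constructed between idempotent completions. We then descend to twisted complexes using Thomason's classification of dense subcategories \cite{Thomason}, which was applied to wrapped categories by Lazarev \cite{Laz2}.

The algebraic core of the construction already gives the following.

\begin{theorem}\label{thm:algebra}
Over every field, there are finitely presented algebras $R$ and $B\neq0$ with $R\cong R\times B$.
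\end{theorem}

See Section \ref{sec:localization} for the proof. For groups, the analogous question is due to Hirshon \cite{Hirshon}; also see \cite{TJ,BM}. As in Abels' non-Hopfian group \cite{Abels}, we use an outer automorphism that moves the center. Our group has two central elements $t_1,t_2$ and an automorphism that multiplies $t_2$ by $t_1^{-1}$. Finitely many relations force the locus $t_1^kt_2=1$ to split off as a direct factor, for every $k\in\Z$. Inverting one more element removes the factors with $k\ge1$, and the automorphism shifts those that remain.

\subsection{Inverting matrices by removing disks}

Let $N$ be a closed spin manifold with fundamental group $\pi$, and let $F\subset T^*N$ be a cotangent fiber. Then $F$ generates $\W(T^*N)$, and its degree zero endomorphism ring is $\K[\pi]$ \cite{Ab1,Ab2}. So a matrix $x$ over $\Z[\pi]$ with $b$ rows and $a$ columns defines a morphism $F^{\oplus a}\to F^{\oplus b}$ and an object $\cone(x)$.

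\begin{theorem}\label{thm:realize}
Let $N^n$, $n\ge7$, be a closed connected stably parallelizable manifold with a circle action, and let $t\in\pi$ be the class of an orbit. Let $S$ be a finite set of matrices over $\Z[\pi]$ that contains $1-t$ and some $1\times2$ matrix. Then there is a Weinstein ball $X_S^{2n}$ such that, over every field,
\[
\Tw\W(X_S)\simeq\Tw\W(T^*N)/(\cone(x):x\in S).
\]
\end{theorem}

See Section \ref{sec:disks}. Lazarev and Sylvan \cite{LS} inverted integers by removing Lagrangian disks introduced by Abouzaid and Seidel \cite{AS2}, and we follow their strategy. They also showed that for simply connected spin $N$, disks in $T^*N$ only represent complexes with integer differentials. To reach the whole group ring, we first attach subcritical handles.

\section{Algebraic splittings}\label{sec:algebra}

In this section, we prove Theorem \ref{thm:algebra} and its categorical analog. Fix a prime $\ell$. We will eventually use both $\ell=2$ and $\ell=3$, in order to cover all characteristics.

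\subsection{A group with a shearing automorphism}\label{sec:group}

Write $[g,g']=gg'g^{-1}g'^{-1}$. Let $\pi$ be the group with generators
\[
t_1,\ t_2,\ h,\ s,\ r,\ a,\ p,\ c,\ d,\ m,\ g_1,\dots,g_4
\]
and the following relations:
\begin{enumerate}
\item[(R1)] $t_1,t_2$ are central, $shs^{-1}=t_1h$, and $rhr^{-1}=t_2h$;
\item[(R2)] $a^\ell=p^\ell=c^\ell=1$ and $h=[c,d]$;
\item[(R3)] $a$ commutes with $c,d,p$ and $mam^{-1}$, and $p$ commutes with $h$;
\item[(R4)] $sps^{-1}=pa$.
\end{enumerate}
Define $\gamma$ by
\[
\gamma(t_2)=t_1^{-1}t_2,\qquad \gamma(r)=rs^{-1},
\]
fixing the other generators. Apart from the centrality of $t_1,t_2$, the only relation involving $t_2$ or $r$ is $rhr^{-1}=t_2h$. It is preserved, since $rs^{-1}hsr^{-1}=t_1^{-1}t_2h$. So $\gamma$ is an automorphism, with inverse $t_2\mapsto t_1t_2$, $r\mapsto rs$.

\begin{lemma}\label{lem:manifold}
For $n\ge7$, there is a closed stably parallelizable $n$-manifold $N$ with $\pi_1(N)=\pi$, a free $T^2$-action whose two circle factors have orbit classes $t_1,t_2$, and a diffeomorphism inducing $\gamma$.
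\end{lemma}

\begin{proof}
Set $t_1=t_2=1$ in the presentation of $\pi$, and let $K$ be the resulting presentation $2$-complex. Let $\sigma_1,\sigma_2$ be the $2$-cells with boundaries $[s,h],[r,h]$. Let $e$ be the $\Z^2$-valued cocycle with $e(\sigma_i)=t_i$ that vanishes on the other $2$-cells. With the appropriate sign convention, the principal $T^2$-bundle $\tilde K\to K$ defined by $e$ has fundamental group $\pi$.

In the free group,
\[
[rs^{-1},h]=(rs^{-1})[s,h]^{-1}(rs^{-1})^{-1}\cdot[r,h].
\]
This identity defines a cellular map $\bar\gamma:K\to K$ that sends $r$ to $rs^{-1}$, sends $\sigma_2$ to $\sigma_2-\sigma_1$ on cellular chains, and is the identity on all other cells. It induces an automorphism of $\pi_1(K)$. On the chains of the universal cover it is given by elementary matrices, so it is a simple homotopy equivalence.

Let $M\in GL_2(\Z)$ be the restriction of $\gamma$ to $t_1,t_2$. Then $\bar\gamma^*e=Me$ as cocycles. Hence the map $\bar\gamma\times M$, defined over the $1$-skeleton, extends to an $M$-equivariant self-map $\tilde\gamma$ of $\tilde K$. This map induces $\gamma$.

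Let $W$ be a smooth regular neighborhood of $K$ in $\mathbb R^{n-1}$. Since $n-1\ge6$, thickenings of $K$ of this dimension are classified by their stable tangent bundles \cite{Wall}. So $\bar\gamma$ is homotopic to a diffeomorphism of $W$. Extend the bundle to $\tilde W\to W$. Lifting the homotopy, we see that $\tilde\gamma$ is homotopic to a diffeomorphism of $\tilde W$.

Take $N=\partial\tilde W$. The inclusion $N\to\tilde W$ is an isomorphism on $\pi_1$, since $K$ has codimension at least three. Finally, $N$ is stably parallelizable, since it is a principal bundle over a hypersurface in $\mathbb R^{n-1}$.
\end{proof}

\subsection{Relations forced by localization}\label{sec:localization}

If $g^\ell=1$, let
\[
\hat g=1-\tfrac1\ell(1+g+\dots+g^{\ell-1})\in\Z[1/\ell][\pi].
\]
This is an idempotent, and $g(1-\hat g)=1-\hat g$. We set $E=\hat a$ and $P=\hat p$. Let $S_0$ consist of the row matrix $(g_1-g_2,\ g_3-g_4)$ together with the elements
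\[
\ell,\quad 1-t_1,\quad 1-E\hat c,\quad 1-EP,\quad 1-(1-E)(1-mEm^{-1}),\quad h-1+E.
\]
Since $r$ and $t_2$ do not appear, $\gamma$ fixes every member of $S_0$. We also define
\[
u=t_2-1,\qquad y=(t_2h-1)P+1-P,\qquad z=E\,rEr^{-1}+1-E.
\]
We will always invert $\ell$. So whenever integer coefficients are needed, we multiply these elements by powers of $\ell$ without changing notation.

\begin{lemma}\label{lem:ring}
Let $\K$ be a field of characteristic different from $\ell$, let $R$ be a graded $\K$-algebra, and let $\K[\pi]\to R^0$ be a homomorphism. Suppose that $t_1,t_2$ are central in $R$ and that the members of $S_0$ are invertible. Then:
\begin{enumerate}
\item $1=E+(1-E)\,mEm^{-1}$;
\item there is a central idempotent $\varepsilon\in R^0$ such that $u$ is invertible in $\varepsilon R$ and zero in $(1-\varepsilon)R$;
\item $z=1-\varepsilon E$;
\item $\gamma(y)$ is invertible if and only if both $y$ and $u$ are invertible.
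\end{enumerate}
\end{lemma}

\begin{proof}
By (R3), the products $E\hat c$, $EP$ and $(1-E)(1-mEm^{-1})$ are idempotents. If $q$ is an idempotent and $1-q$ is invertible, then $q=0$. So all three products vanish, and the vanishing of the last one is (1).

The idempotent $E$ commutes with $c$ and $d$, and $cE=E$ because $E\hat c=0$. Hence $h=[c,d]$ satisfies $hE=Eh=E$. Let $w=(h-1+E)^{-1}$. From $E(h-1+E)=E$ we get $Ew=E$. Therefore
\[
(h-1)E=0,\qquad (h-1)w=1-E.
\]
Put $E'=rEr^{-1}$ and $w'=rwr^{-1}$. Conjugating by $r$ gives $(t_2h-1)E'=0$ and $(t_2h-1)w'=1-E'$. Multiply these equations on the left by $E$. Since $E(t_2h-1)=uE$, we obtain
\begin{equation}\label{eq:EE}
uEE'=0,\qquad EE'=E-uEw'.
\end{equation}
It follows that $uE=u^2Ew'$. By (1) and the centrality of $u$, we get $u=u^2v$, where
\[
v=Ew'+(1-E)mEw'm^{-1}.
\]

Let $\varepsilon=uv$. Then $\varepsilon^2=u^2v^2=\varepsilon$ and $u(1-\varepsilon)=0$. For any $x\in R$,
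\[
\varepsilon x(1-\varepsilon)=vx\,u(1-\varepsilon)=0,\qquad (1-\varepsilon)x\varepsilon=u(1-\varepsilon)\,xv=0.
\]
So $\varepsilon$ is central, and $\varepsilon v$ is an inverse of $u$ in $\varepsilon R$. This proves (2).

By the first equation in \eqref{eq:EE}, $\varepsilon EE'=0$. By the second, $(1-\varepsilon)EE'=(1-\varepsilon)E$. Hence $EE'=(1-\varepsilon)E$, which gives (3).

Since $EP=0$, we have $aP=P$ and $pE=E$. So $pa$ acts as $p$ on $P$, as $a$ on $E$, and as the identity on $1-P-E$. By (R4), $sPs^{-1}=\widehat{pa}=P+E$. Also $s(t_1^{-1}h)s^{-1}=h$. Therefore
\begin{align*}
s\gamma(y)s^{-1}&=(t_2h-1)(P+E)+1-P-E\\
&=(t_2h-1)P+uE+(1-P-E).
\end{align*}
This element is block diagonal with respect to the idempotents $P$, $E$, $1-P-E$. The first block is invertible if and only if $y$ is. The second block is invertible if and only if $E\in uR$, and by (1) this holds if and only if $u$ is invertible. This proves (4).
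\end{proof}

Next we check that these conditions are compatible with $u=0$.

\begin{lemma}\label{lem:model}
If the characteristic of $\K$ is not $\ell$, there is a non-zero $\K[\pi]$-module $V$ on which $y$ and the members of $S_0$ act invertibly and $t_2$ acts as the identity.
\end{lemma}

\begin{proof}
Work over the rational function field $\overline\K(\tau)$, and let $\omega$ be a primitive $\ell$-th root of unity. Let $V=\bigoplus_{k\in\Z}V_k$, where the $V_k$ are copies of one vector space of countably infinite dimension. Let $V'=\bigoplus_{k\ne0}V_k$. We define the action as follows.
\begin{itemize}
\item $t_1=\tau$ and $t_2=r=1$.
\item $h=\tau^k$ on $V_k$, and $s$ is the shift $V_{k+1}\to V_k$.
\item $a=\omega$ on $V_0$ and $a=1$ on $V'$.
\item $p=\omega$ on $V_k$ for $k\ge1$, and $p=1$ on the other summands.
\item $m$ is any automorphism that exchanges $V_0$ and $V'$.
\end{itemize}

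Let $c,d$ be the identity on $V_0$. On $V'$, the operator $h$ is diagonal, and each eigenvalue $\tau^k$, $k\ne0$, has countably infinite multiplicity. So we can split $V'$ into $\ell$-dimensional blocks on which
\[
h=\operatorname{diag}(\tau^k,\dots,\tau^k,\tau^{-(\ell-1)k})
\]
for some $k\neq0$. On each block, let $c$ permute the basis cyclically. Since the block has determinant one, there is a diagonal $d$ with $[c,d]=h$.

Finally, choose an isomorphism $(\alpha,\beta):V\oplus V\to V$. Every endomorphism of $V$ is a sum of two automorphisms \cite{Zelinsky}. So we can choose $g_1,\dots,g_4$ with $g_1-g_2=\alpha$ and $g_3-g_4=\beta$.

The relations (R1)--(R4) hold by construction. The idempotents $E$, $P$ and $mEm^{-1}$ are the projections to $V_0$, $\bigoplus_{k\ge1}V_k$ and $V'$. Hence the three products in $S_0$ vanish. The elements $1-t_1$, $h-1+E$ and $y$ act on each $V_k$ by non-zero scalars.
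\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:algebra}]
Choose $\ell$ different from the characteristic. Let $R$ be the algebra obtained from $\K[\pi]$ by universally inverting $S_0$ and $y$. It is finitely presented, and $t_1,t_2$ remain central.

The automorphism $\gamma$ identifies $R$ with the localization at $S_0$ and $\gamma(y)$. By Lemma \ref{lem:ring}(4) and (2), the latter is $R[u^{-1}]=\varepsilon R$. So
\[
R=\varepsilon R\times(1-\varepsilon)R\cong R\times B,\qquad B=R/(u).
\]
The algebra $B$ is finitely presented, and it is non-zero by Lemma \ref{lem:model}.
\end{proof}

\subsection{Splitting the localized category}\label{sec:category}

Let $N$ be as in Lemma \ref{lem:manifold}, and let $A=C_*(\Omega N;\K)$. By \cite{Ab1,Ab2}, we may identify $\Tw\W(T^*N)$ with the category of finite twisted complexes over $A$, so that $F$ is the free module. For a set $S$ of matrices, let $\C(S)$ be the idempotent completion of
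\[
\Tw\W(T^*N)/(\cone(x):x\in S).
\]
A matrix becomes invertible in $\C(S)$ exactly when its cone lies in the thick subcategory generated by these objects.

A circle action on $N$ defines a natural automorphism of the identity functor on $A$-modules, namely parallel transport along the orbits. On $F$, this automorphism is the orbit class. It descends to every quotient category, because morphisms in the quotient are fractions of morphisms upstairs. Hence $t_1,t_2$ are central in the whole graded endomorphism ring of $F$ in $\C(S)$. If $S\supset S_0$ and the characteristic is not $\ell$, then Lemma \ref{lem:ring} applies to this ring.

\begin{proposition}\label{prop:split}
Over every field, there is a quasi-equivalence
\[
\C(S_0,y)\simeq\C(S_0,y)\times\C(S_0,y,z).
\]
If the characteristic is not $\ell$, then $\C(S_0,y,z)\ne0$.
\end{proposition}

\begin{proof}
In characteristic $\ell$, we have $\cone(\ell)=F\oplus F[1]$, so all these categories are zero. Assume that the characteristic is not $\ell$.

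The diffeomorphism in Lemma \ref{lem:manifold} induces an autoequivalence of $\Tw\W(T^*N)$ that takes $\cone(x)$ to $\cone(\gamma(x))$. Since $\gamma$ fixes $S_0$, it gives $\C(S_0,y)\simeq\C(S_0,\gamma(y))$. By Lemma \ref{lem:ring}(4), $y$ and $u$ are invertible in $\C(S_0,\gamma(y))$, and $\gamma(y)$ is invertible in $\C(S_0,y,u)$. So these are quotients by the same thick subcategory, and
\begin{equation}\label{eq:shift}
\C(S_0,y)\simeq\C(S_0,y,u).
\end{equation}

Now work in $\C(S_0,y)$. The idempotent $\varepsilon$ splits $F$ as $F'\oplus F''$, where $F'$ is the image of $\varepsilon$. Since $\varepsilon$ is central in the graded endomorphism ring, there are no morphisms of any degree between $F'$ and $F''$. As $F$ split-generates,
\[
\C(S_0,y)=\langle F'\rangle\times\langle F''\rangle,
\]
where the brackets denote thick closures.

By Lemma \ref{lem:ring}(2), $\cone(u)\cong F''\oplus F''[1]$. So $\C(S_0,y,u)\simeq\langle F'\rangle$. By Lemma \ref{lem:ring}(3), $\cone(z)\cong EF'\oplus EF'[1]$. By Lemma \ref{lem:ring}(1), $F'$ is a summand of $EF'\oplus EF'$. So $\cone(z)$ split-generates $\langle F'\rangle$, and $\C(S_0,y,z)\simeq\langle F''\rangle$. Together with \eqref{eq:shift}, this proves the first claim.

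Finally, view the module $V$ from Lemma \ref{lem:model} as an $A$-module through $A\to H_0(A)=\K[\pi]$. The functor $-\otimes_AV$ kills the cones of $y$ and of the members of $S_0$, so it is defined on $\C(S_0,y)$. It takes $F$ to $V$ and $u$ to zero. Hence it takes $F''$ to $V\neq0$.
\end{proof}

\section{Geometric realization}\label{sec:geometry}

\subsection{Handles and wrapped categories}

We first recall the results that we need.

\begin{enumerate}
\item[(W1)] Suppose that $Z'$ is obtained from a Weinstein domain $Z$ by attaching Weinstein handles, and that the index $n$ handles have co-cores $D_1,\dots,D_k$. Then
\[
\Tw\W(Z)\simeq\Tw\W(Z')/(D_1,\dots,D_k);
\]
see \cite{GPS}. So subcritical handles do not change the category, which gives \eqref{eq:sum}. Neither do handles attached along a loose link, since their co-cores are zero objects; see \cite{BEE,Laz1}.

For subcritical handles, the equivalence is Viterbo restriction \cite{AS1,Irie}. If the Liouville form vanishes on a Lagrangian $D\subset Z'$ outside $Z$, then this functor takes $D$ to $D\cap Z$.

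\item[(W2)] The equivalence between $\Tw\W(T^*N)$ and twisted complexes over $A=C_*(\Omega N)$ takes a Lagrangian $L$ to a module $\mathcal M(L)$. The reduction $\mathcal M(L)\otimes_A\K[\pi]$ is the Floer complex of $L$ and the zero-section, with local coefficients in $\K[\pi]$; see \cite{Ab1,Ab2}.

\item[(W3)] For a compact manifold $U$ with boundary, let $T^*U$ be the Weinstein domain whose handles correspond to those of $U$. The Liouville form vanishes on the zero-section, which has Legendrian boundary.

Let $\Lambda$ be a closed Legendrian in the boundary of a Weinstein domain, and let $Q$ be a cobordism with incoming boundary $\Lambda$. One can attach Weinstein handles in an arbitrarily small neighborhood of $\Lambda$, one for each handle of $Q$. They contain a Lagrangian copy of $Q$ on which the Liouville form vanishes. We call this \emph{attaching $Q$ along $\Lambda$}. Attaching $Q$ to $T^*U$ along $\partial U$ gives $T^*(U\cup Q)$.

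If a domain is obtained from disjoint copies of $T^*D^n$ by attaching handles away from the boundaries of the zero-sections, then after a Weinstein homotopy these zero-sections are co-cores of index $n$ handles. See \cite{EGL,LS}.
\end{enumerate}

The next lemma allows us to recognize a two-term complex from its reduction. We use homological gradings and derived tensor products.

\begin{lemma}\label{lem:nakayama}
Let $B$ be a dg algebra with $H_j(B)=0$ for $j<0$, and let $\mathcal M$ be a perfect $B$-module. Suppose that $\mathcal M\otimes_BH_0(B)$ is quasi-isomorphic to a complex $x:H_0(B)^a\to H_0(B)^b$ in degrees $1$ and $0$. Then $\mathcal M\simeq\cone(x:B^a\to B^b)$.
\end{lemma}

\begin{proof}
The lowest non-zero homology group of a bounded below module agrees with that of its reduction. So $\mathcal M$ has no negative homology, and $H_0(\mathcal M)=\operatorname{coker}x$. Choose a map $B^b\to\mathcal M$ inducing the quotient map, and let $\mathcal M'$ be its fiber.

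The reduction of $\mathcal M'$ is $H_0(B)^a$, placed in degree zero. So there is a map $B^a\to\mathcal M'$ that is a quasi-isomorphism after reduction, and hence a quasi-isomorphism. The composite $B^a\to\mathcal M'\to B^b$ is determined by its effect on $H_0$, which is $x$.
\end{proof}

\subsection{Lagrangian disks from complexes in the base}\label{sec:disks}

Let $N^n$, $n\ge7$, be a closed connected manifold with a fixed stable framing. The framing gives a spin structure on $N$. It also gives a stable complex trivialization of the tangent bundle of $T^*N$, which induces the canonical grading.

\begin{proposition}\label{prop:disks}
Let $K_1,\dots,K_k$ be finite connected complexes of dimension at most three, with maps to $N$. There is a Weinstein domain $Z$, obtained from $T^*N$ by attaching subcritical handles, and there are disjoint Lagrangian disks $D_1,\dots,D_k\subset Z$ such that:
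\begin{enumerate}
\item the stable complex trivialization extends over $Z$;
\item after a Weinstein homotopy, the $D_i$ are co-cores of index $n$ handles;
\item the restriction $L_i$ of $D_i$ to $T^*N$ has $\mathcal M(L_i)\otimes_A\K[\pi]\simeq C_*(K_i;\K[\pi])$, up to a shift;
\item $D_i\cdot N=\pm\chi(K_i)$.
\end{enumerate}
\end{proposition}

\begin{proof}
Since $n\ge7$, we may assume that the $K_i$ are disjointly embedded in $N$. Let $U_i$ be disjoint smooth regular neighborhoods of them. By the Hirsch--Po\'enaru theorem, $U_i$ has a codimension zero immersion into $D^n$ that induces the given stable framing. By general position, we may assume that this immersion is an embedding near $K_i$. After shrinking $U_i$, we get an embedding $U_i\subset\operatorname{int}D^n$.

Start with $\coprod_iT^*U_i$, and let $\Lambda_i=\partial U_i$. Choose a Hamiltonian on $T^*U_i$ that equals the Liouville coordinate near the boundary and restricts to a Morse function on $U_i$. Let $U_i'$ be the image of $U_i$ under its flow for a small time $\delta$, whose sign we fix below. The boundary $\Lambda_i'$ of $U_i'$ is a Reeb push-off of $\Lambda_i$.

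We now make two attachments, in disjoint regions of the boundary:
\begin{itemize}
\item attach $N\setminus\coprod_i\operatorname{int}U_i$ along $\coprod_i\Lambda_i$;
\item for each $i$, attach $D^n\setminus\operatorname{int}U_i$ along $\Lambda_i'$.
\end{itemize}
Let $Z$ be the resulting domain, and let $D_i=U_i'\cup(D^n\setminus\operatorname{int}U_i)$. This is a Lagrangian disk in $Z$.

The first attachment alone produces $T^*N$. The cobordism $D^n\setminus\operatorname{int}U_i$ is connected and has non-empty outgoing boundary, so it can be built without $n$-handles. Thus $Z$ is obtained from $T^*N$ by attaching subcritical handles. The stable framings of $N$ and $D^n$ agree on $U_i$, which gives (1).

To prove (2), push the Weinstein structure of $T^*U_i$ forward by the Hamiltonian flow. This is a Weinstein homotopy that is constant near the boundary, and it makes $U_i'$ the zero-section. For the new structure, the second attachment alone produces $\coprod_iT^*D^n$, with zero-sections $D_i$. The remaining handles are attached away from $\partial D_i$. So (2) follows from (W3).

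By (W1), $L_i$ is the cylindrical extension of $U_i'$ in $T^*N$. It meets $N$ only inside $T^*U_i$, and the Liouville form vanishes on both Lagrangians outside $T^*U_i$. By the integrated maximum principle \cite[Lemma 7.2]{AS1}, all Floer strips stay in $T^*U_i$.

For small $\delta$, the Floer complex is therefore the Morse complex of our function on $U_i$, with coefficients pulled back from $\K[\pi]$. There is no sign twist, because the spin structures that $U_i$ inherits from $N$ and $D^n$ agree. This complex is equivalent to the chain complex of $U_i$ or of $(U_i,\partial U_i)$, depending on the sign of $\delta$. We choose the sign that gives $U_i$. Then (3) follows from (W2), and (4) follows by taking Euler characteristics.
\end{proof}

\begin{proposition}\label{prop:ball}
Let $Z^{2n}$, $n\geq3$, be a connected Weinstein domain with a stable complex trivialization of $TZ$ and with $H^n(Z;\Z)=0$. Then a flexible Weinstein cobordism can be attached to $Z$ to give a Weinstein ball, whose grading restricts to the one defined by the trivialization.
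\end{proposition}

\begin{proof}
The pair $(Z,\partial Z)$ is $(n-1)$-connected. So framed surgery on the boundary lets us attach smooth handles of index at most $n-1$, extending the stable framing, until the manifold is $(n-2)$-connected. Its $n$-th cohomology is still zero. Hence $H_n=0$ and $H_{n-1}$ is free.

Attach framed $n$-handles along a basis of $H_{n-1}$. The result is contractible with simply connected boundary, so it is a ball by the h-cobordism theorem.

The handles have index at most $n$. So the stable trivialization determines an almost complex structure on the cobordism that extends the one on $Z$. The existence theorem for flexible Weinstein cobordisms \cite[Theorem 13.1]{CE} completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:realize}]
We associate a complex $K_x\to N$ to each $x\in S$. For $x=1-t$, let $K_x$ be an orbit of the circle action.

For the other matrices, let $\Gamma\to N$ be a wedge of circles representing generators of $\pi$. The action extends this to a map $S^1\times\Gamma\to N$, which is surjective on $\pi_1$. Suppose that $x$ has $b$ rows and $a$ columns, and lift it to a matrix over $\Z[\pi_1(S^1\times\Gamma)]$. Since $S^1\times\Gamma$ is aspherical, the second homotopy group of $(S^1\times\Gamma)\vee\bigvee_bS^2$ is free of rank $b$ over this ring. Attach $a$ three-cells according to the lifted matrix, and let $K_x$ be the result. It retracts to $S^1\times\Gamma$ and so maps to $N$. By construction, $\chi(K_x)=b-a$ and
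\begin{equation}\label{eq:chains}
C_*(K_x;\K[\pi])=C_*(S^1\times\Gamma;\K[\pi])\oplus\cone(x)[2].
\end{equation}

Apply Proposition \ref{prop:disks} to these complexes, obtaining $Z$ and the disks $D_x$. Let $Z_S\subset Z$ be the Weinstein subdomain obtained by removing the handles with co-cores $D_x$. By (W1),
\[
\Tw\W(Z_S)\simeq\Tw\W(T^*N)/(L_x:x\in S).
\]

By Lemma \ref{lem:nakayama}, $L_{1-t}$ is a shift of $\cone(1-t)$. As explained in Section \ref{sec:category}, $t$ comes from a natural automorphism of the identity functor. So in the quotient by $L_{1-t}$, the endomorphism algebra $A'$ of $F$ has homology $H_*(A)[(1-t)^{-1}]$. In particular, $A'$ has no negative homology and $H_0(A')=\K[\pi][(1-t)^{-1}]$.

The first summand in \eqref{eq:chains} is the cone of $1-t$ acting on $C_*(\Gamma;\K[\pi])$, so it becomes acyclic over $H_0(A')$. We now apply Lemma \ref{lem:nakayama} to $A'$. It shows that $L_x$ is a shift of $\cone(x)$ in the quotient by $L_{1-t}$. Therefore
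\[
\Tw\W(Z_S)\simeq\Tw\W(T^*N)/(\cone(x):x\in S).
\]

Evaluation on $[N]$ identifies $H^n(Z;\Z)$ with $\Z$. The group $H^n(Z_S;\Z)$ is its quotient by the classes dual to the removed co-cores, that is, by the integers $\chi(K_x)$. For a $1\times2$ matrix, this integer is $-1$. So $H^n(Z_S;\Z)=0$.

Proposition \ref{prop:ball} now gives a Weinstein ball $X_S$. By (W1), it has the same category of twisted complexes as $Z_S$. The construction does not depend on the field.
\end{proof}

\subsection{Absorbing a ball}\label{sec:proof}

We use the following form of Thomason's theorem \cite{Thomason}. Let $\mathcal D$ be a strictly full triangulated subcategory of a triangulated category $\mathcal T$, and suppose that every object of $\mathcal T$ is a summand of an object of $\mathcal D$. Then $\mathcal D$ consists exactly of the objects whose class lies in the image of $K_0(\mathcal D)\to K_0(\mathcal T)$.

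\begin{proof}[Proof of Theorem \ref{thm:main}]
Fix $\ell\in\{2,3\}$. Take $N$ from Lemma \ref{lem:manifold}, with the circle action whose orbit class is $t_1$. The set $S_0$ contains $1-t_1$ and a $1\times2$ matrix. So Theorem \ref{thm:realize} gives Weinstein balls
\[
X^{(\ell)}=X_{S_0\cup\{y\}},\qquad Y^{(\ell)}=X_{S_0\cup\{y,z\}}.
\]
The idempotent completions of their categories of twisted complexes are $\C(S_0,y)$ and $\C(S_0,y,z)$. By Proposition \ref{prop:split} and \eqref{eq:sum}, the categories $\Tw\W(X^{(\ell)})$ and $\Tw\W(X^{(\ell)}\natural Y^{(\ell)})$ have quasi-equivalent idempotent completions, over every field.

Each of $\Tw\W(X^{(\ell)})$ and $\Tw\W(Y^{(\ell)})$ is generated by the image of $F$. The $1\times2$ matrix in $S_0$ gives an isomorphism $F\oplus F\cong F$, so both Grothendieck groups vanish. By Thomason's theorem, each of $\Tw\W(X^{(\ell)})$ and $\Tw\W(X^{(\ell)}\natural Y^{(\ell)})$ consists of the objects of its idempotent completion with trivial class in $K_0$. Any quasi-equivalence of the completions preserves this condition. Hence
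\[
\Tw\W(X^{(\ell)})\simeq\Tw\W(X^{(\ell)}\natural Y^{(\ell)}).
\]

Set $X=X^{(2)}\natural X^{(3)}$ and $Y=Y^{(2)}\natural Y^{(3)}$. Taking the product of the two equivalences gives $\Tw\W(X)\simeq\Tw\W(X\natural Y)$.

The characteristic of any field differs from at least one of $2$ and $3$. So $\Tw\W(Y)\ne0$ by Proposition \ref{prop:split}. Since wrapped Floer cohomology groups are unital modules over $SH^*(Y)$, we conclude that $SH^*(Y)\ne0$.
\end{proof}

\end{document}
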